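\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\zz}{\mathbf{Z}}
\newcommand{\rr}{\mathbf{R}}
\newcommand{\s}{\sigma}

\title{On the $L^1$ embedding problem for\\ automorphism groups of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Mapping class groups embed quasi-isometrically in finite products of trees, and hence in $L^1$. We prove that $\Aut(F_n)$ for $n\ge 3$ and $\Out(F_n)$ for $n\ge 4$ do not. The obstruction is a configuration of three elements, which we call a \emph{Gersten triple}, and it applies to maps that are not equivariant. We first rule out embeddings in CAT(0) spaces, in finite products of hyperbolic spaces and in mapping class groups. We then rule out embeddings in $L^1$, and in every Banach lattice of finite cotype. In particular, these groups do not embed quasi-isometrically in any CAT(0) cube complex, even of infinite dimension, or in any hierarchically hyperbolic space.
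\end{abstract}

\section{Introduction}

A recurring problem about automorphism groups of free groups is to decide how much of the geometry of mapping class groups they share. Bestvina, Bromberg and Fujiwara \cite{bbf} showed that a mapping class group embeds quasi-isometrically in a finite product of Gromov hyperbolic spaces. Hume \cite{hu} showed that the factors can be taken to be trees, so that the group also embeds quasi-isometrically in $L^1$. Let $F_n$ be the free group of rank $n$. Bestvina and Feighn \cite{bf} went part of the way toward an analogue for $\Out(F_n)$: they constructed an action on a finite product of hyperbolic spaces in which every exponentially growing automorphism has positive translation length. As far as we know, it has remained open whether $\Aut(F_n)$ or $\Out(F_n)$, for large $n$, has any quasi-isometric embedding in such a product, or in $L^1$.

Throughout, groups carry word metrics, and a \emph{quasi-isometric embedding} is a map $f$ for which there are constants $L,C$ with
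$$L^{-1}d(x,y)-C\le d(f(x),f(y))\le L\,d(x,y)+C .$$
We never assume that $f$ is equivariant.

Several negative results are known. Gersten \cite{ge} proved that $\Aut(F_n)$ for $n\ge 3$ and $\Out(F_n)$ for $n\ge4$ are not CAT(0) groups, and Brendle and Hamidi-Tehrani \cite{bht} proved that they are not subgroups of mapping class groups. Both proofs need a homomorphism. The same groups have exponential Dehn function \cite{bv,hm}, so they are not quasi-isometric to CAT(0) spaces or to coarse median spaces \cite{bo1}. This does not prevent an embedding, as the inclusion of Sol in a product of two hyperbolic planes shows. Munro and Petyt \cite{mp} exclude coarse median structures on many free-by-cyclic groups by playing branching flats against bounds on dimension, but in our problem the dimension of the target is unrestricted. (See \cite{bbp} for recent work on quasi-isometric embeddings between cubical groups.) Finally, the two familiar obstructions to embedding a group in $L^1$ are Heisenberg subgroups \cite{ck1} and expanders. Neither occurs in $\Out(F_n)$, whose solvable subgroups are virtually abelian \cite{bfh} and which is boundary amenable \cite{bgh}.

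Our plan is taken from \cite{bht}. The nonlinear groups of Formanek and Procesi \cite{fp} contain products of two commuting elements that are conjugate to one of their factors. Brendle and Hamidi-Tehrani measure such elements by a size that is invariant under conjugation, and to which both factors contribute. The other factor must then contribute nothing, and in the end a free group is forced to be abelian. Their size is an intersection number of essential reduction systems. We replace it with a size defined by the embedding itself, the greatest rate at which the embedding stretches the cosets of a cyclic subgroup. This rate is a conjugacy invariant even when the embedding is not equivariant. Applied to a relation found by Gersten, it gives our first result.

\medskip\noindent{\bf Theorem A}\quad{\sl Let $G$ be $\Aut(F_n)$ with $n\ge3$, or $\Out(F_n)$ with $n\ge4$. Then $G$ has no quasi-isometric embedding in a CAT(0) space, in a finite product of geodesic hyperbolic spaces, or in a mapping class group.}
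\medskip

The proof uses the strict convexity of CAT(0) metrics, which $L^1$ lacks. To reach $L^1$ we bring in a free group that centralizes one of Gersten's elements. The comparison of sizes now forces large binary trees in this free group to embed in Hilbert space with bounded distortion, which is impossible by a theorem of Bourgain \cite{bou}.

\medskip\noindent{\bf Theorem B}\quad{\sl Let $G$ be as in Theorem A. Then $G$ has no quasi-isometric embedding in $L^1$. More generally, it has none in any Banach lattice of finite cotype, or in any $\ell^1$-sum of CAT(0) spaces.}
\medskip

The condition on cotype is sharp, and it follows from the proof that $G$ does not embed in any median space or any hierarchically hyperbolic space (Corollary~\ref{final}). Both theorems hold for Gersten's free-by-cyclic group as well. The groups $\Aut(F_2)$ and $\Out(F_2)$ are commensurable with mapping class groups, so they do embed in $L^1$. The one case that we leave undecided is $\Out(F_3)$.

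Section 2 recalls Gersten's relation and introduces the invariant. In Section 3 we find the configuration we need inside automorphism groups of free groups. Sections 4 and 5 contain the proofs of Theorems A and B. The argument of Section 5 would also give Theorem A, but the direct proof is short and displays the mechanism, so we present it first. Section 5 does not rely on Section 4.

\section{The method of Gersten}

Let $G$ be a finitely generated group, with word length $|g|$ and metric $d(g,h)=|g^{-1}h|$. A finitely generated subgroup $K$ is \emph{undistorted} if there is $\kappa>0$ with $|w|\ge\kappa|w|_K$ for all $w\in K$, where $|w|_K$ is a word length on $K$.

\begin{definition}
Two commuting elements $t,a\in G$ form a \emph{Gersten pair} if
\begin{enumerate}
\item $ta$ and $ta^{-1}$ are both conjugate to $t$ in $G$, and
\item $\langle a\rangle$ is infinite and undistorted.
\end{enumerate}
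We call $(t,a,a')$ a \emph{Gersten triple} if, in addition, $a'$ commutes with $t$, and $a,a'$ freely generate an undistorted subgroup of $G$.
\end{definition}

Gersten's observation was that if $G$ acts on a CAT(0) space and $\langle t,a\rangle$ translates a flat, then the vectors $t$, $t+a$ and $t-a$ have equal length, so that $a=0$. Without an action there are no translation lengths. We find a substitute in the asymptotic cone.

Fix a nonprincipal ultrafilter $\omega$ on the positive integers. If $X$ is a metric space with base point $o$, let $X_\omega$ be the set of sequences $(x_i)$ with $d(o,x_i)=O(i)$, with the pseudometric
$$d_\omega\big((x_i),(y_i)\big)=\lim_\omega d(x_i,y_i)/i .$$
We do not identify points at distance zero. Thus $G_\omega$ is a group under termwise multiplication, $d_\omega$ is left invariant, and $G$ is the subgroup of constant sequences. Note that $d_\omega(p,ph)=0$ whenever $h$ is a bounded sequence.

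We say that a pseudometric $D$ on $G_\omega$ is \emph{admissible}, with constant $L$, if
$$L^{-1}d_\omega\le D\le L\,d_\omega .$$
We do not ask that $D$ be left invariant. A quasi-isometric embedding $G\to X$ induces a map $G_\omega\to X_\omega$, and the pullback of the pseudometric of $X_\omega$ is admissible. The same is true for any pseudometric on $X_\omega$ that is bi-Lipschitz equivalent to the given one.

By an \emph{exponent} we mean a sequence $m=(m_i)$ of nonnegative integers such that $m_i=O(i)$ and the number $\|m\|=\lim_\omega m_i/i$ is positive. For $g\in G$ we write $g^m=(g^{m_i})\in G_\omega$.

\begin{definition}
Let $D$ be admissible. The \emph{stretch} of $g\in G$ is
$$\s(g)=\sup\left\{\frac{D(p,\,pg^m)}{\|m\|}\ \Big|\ p\in G_\omega,\ m\text{ an exponent}\right\}.$$
\end{definition}

The stretch is finite, since $\s(g)\le L|g|$.

\begin{lemma}\label{stretch}
Let $g,h\in G$.
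\begin{enumerate}
\item[\rm(i)] $\s(hgh^{-1})=\s(g)$.
\item[\rm(ii)] For each integer $r\ge1$, the supremum of $D(p,pg^{rm})/(r\|m\|)$ over all $p$ and $m$ equals $\s(g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The points $p$ and $p(hgh^{-1})^m$ are at distance zero from $ph$ and $phg^m$ respectively. As $p$ ranges over $G_\omega$, so does $ph$, which proves (i). For (ii), any exponent differs by a bounded sequence from one of the form $rm$.
\end{proof}

\begin{corollary}\label{equal}
Let $(t,a)$ be a Gersten pair, with $|a^k|\ge\kappa|k|$ for all $k$. Let $D$ be admissible with constant $L$, and put $\s=\s(t)$. Then
$$D(p,pu^m)\le\s\|m\|\qquad\text{for }u\in\{t,\ ta,\ ta^{-1}\}$$
and all $p$ and $m$. Moreover $\s\ge\kappa/L>0$.
\end{corollary}

\begin{proof}
The first statement is Lemma~\ref{stretch}(i). The points $p(ta^{-1})^m$ and $p(ta)^m$ are each within $\s\|m\|$ of $p$. They differ by right multiplication by $a^{2m}$, so they are at least $2\kappa\|m\|/L$ apart.
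\end{proof}

\section{The connection with automorphism groups}

The only fact about automorphisms of free groups that we use later is the following. Its proof occupies this section.

\begin{claim}\label{key}
The groups $\Aut(F_n)$ for $n\ge3$ and $\Out(F_n)$ for $n\ge4$ contain Gersten triples.
\end{claim}

Let $F_3=\langle b,x,y\rangle$, and let $\iota_w$ denote the inner automorphism $u\mapsto wuw^{-1}$. Define $t\in\Aut(F_3)$ by
$$t(b)=b,\qquad t(x)=xb,\qquad t(y)=yb^{-1},$$
and put $a=\iota_b$ and $a'=\iota_{xbx^{-1}}$. The subgroup of $\Aut(F_3)$ generated by $t$ and the inner automorphisms is \emph{Gersten's group} $F_3\rtimes\zz$ from \cite{ge}, written in a different basis. The elements $a$ and $a'$ freely generate a subgroup, which we call $K$.

\begin{lemma}\label{relations}
The element $t$ commutes with $a$ and $a'$, and
$$\iota_x^{-1}\,t\,\iota_x=ta,\qquad \iota_y^{-1}\,t\,\iota_y=ta^{-1}.$$
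\end{lemma}

\begin{proof}
We have $t\iota_w=\iota_{t(w)}t$ for every $w$. Since $t$ fixes $b$ and $xbx^{-1}$, it commutes with $a$ and $a'$. Also $\iota_w^{-1}t\iota_w=\iota_{w^{-1}t(w)}t$, and we take $w=x$ and $w=y$.
\end{proof}

It remains to show that $K$ is undistorted. This needs some care, because the larger group $\langle\iota_b,\iota_x\rangle$ is exponentially distorted. We use two published results. The first combines the main theorem of \cite{prw} with the standard properties of centralizers in \cite[Chapter III.$\Gamma$.4]{bh}.

\begin{theorem}\label{cat0}
The group $\Aut(F_2)$ acts properly and cocompactly on a CAT(0) space. Consequently the centralizer of each of its elements is finitely generated and undistorted.
\end{theorem}

\begin{theorem}[Handel and Mosher, \cite{hm}]\label{splitting}
The stabilizer in $\Out(F_n)$ of the conjugacy class of any free splitting of $F_n$ is finitely generated and undistorted.
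\end{theorem}

Let $A=\langle b,x\rangle\cong F_2$. The group $K$ preserves $A$ and acts on it faithfully, so we may also regard it as a subgroup of $\Aut(A)$.

\begin{lemma}\label{ranktwo}
The group $K$ is undistorted in $\Aut(A)$.
\end{lemma}

\begin{proof}
Let $\tau\in\Aut(A)$ be given by $\tau(b)=b$ and $\tau(x)=xb$, and let $C$ be its centralizer. The image of $\tau$ in $\Out(A)\cong GL_2(\zz)$ is an elementary matrix, whose centralizer consists of its powers and their negatives. An inner automorphism $\iota_w$ commutes with $\tau$ exactly when $w\in\Fix(\tau)$. Hence $C$ contains $\Fix(\tau)\times\langle\tau\rangle$ with index at most two. By Theorem~\ref{cat0}, the free group $\Fix(\tau)$ is finitely generated and undistorted in $\Aut(A)$. Now $K$ is a finitely generated subgroup of this free group, and so is undistorted in it.
\end{proof}

For $n\ge4$, write $F_n=\langle b,x,z_3,\dots,z_n\rangle$ with $z_3=y$. Extending automorphisms of $F_3$ by the identity on $z_4,\dots,z_n$ gives homomorphisms
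\begin{equation}\label{maps}
\Aut(F_3)\longrightarrow\Aut(F_n)\longrightarrow\Out(F_n).
\end{equation}

\begin{lemma}\label{undistorted}
For $n\ge4$, the composition \eqref{maps} is injective on $K$, and the image of $K$ is undistorted in $\Out(F_n)$.
\end{lemma}

\begin{proof}
Consider the free splitting of $F_n$ whose quotient graph has one vertex, with group $A$, and one loop for each of $z_3,\dots,z_n$. The elements of its stabilizer that act trivially on this graph form a subgroup $S$ of finite index. They are the outer automorphisms having a representative $\phi$ with $\phi(A)=A$ and $\phi(z_i)\in Az_iA$ for all $i$. By Theorem~\ref{splitting}, $S$ is finitely generated and undistorted.

Since $A$ is its own normalizer, two such representatives differ by $\iota_u$ for some $u\in A$. Hence exactly one of them satisfies $\phi(z_n)\in z_nA$. These preferred representatives are closed under composition, so restricting them to $A$ defines a homomorphism $r\colon S\to\Aut(A)$.

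An element $w\in K$ conjugates $b$, $x$ and $y$ by an element of $A$, and fixes $z_4,\dots,z_n$. It is therefore the preferred representative of a class in $S$, and $r$ sends this class to $w\in\Aut(A)$. Homomorphisms between finitely generated groups are Lipschitz. Using Lemma~\ref{ranktwo}, we obtain constants $C_1,C_2,C_3$ with
$$|w|_K\le C_1|w|_{\Aut(A)}\le C_2|w|_S\le C_3|w|_{\Out(F_n)}$$
for all $w\in K$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{key}]
The relations of Lemma~\ref{relations} persist under the maps \eqref{maps}. Lemma~\ref{undistorted} thus gives a Gersten triple in $\Out(F_n)$ for $n\ge4$. The maps \eqref{maps} are Lipschitz, so $K$ is also undistorted in $\Aut(F_3)$ and in $\Aut(F_n)$.
\end{proof}

\begin{remark}
By the same reasoning, $(t,a,a')$ is a Gersten triple in every finitely generated subgroup of $\Aut(F_n)$ that contains Gersten's group. Theorems A and B therefore hold for all of these subgroups.
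\end{remark}

\section{Gersten pairs obstruct embeddings in CAT(0) spaces}

The relations of a Gersten pair let us replace a segment in the direction of $t$ by a quadrilateral whose four sides again point in the direction of $t$, up to conjugacy. We apply this to a segment that is stretched almost as much as possible. The reader may recognize the argument used to keep diamond and Laakso graphs out of Hilbert space, as in \cite{lp}.

Recall that if $c$ is the point that divides a geodesic from $p$ to $p'$ in a CAT(0) space in the ratio $\lambda:(1-\lambda)$, then every point $z$ satisfies
\begin{equation}\label{cn}
d(z,c)^2\le(1-\lambda)\,d(z,p)^2+\lambda\, d(z,p')^2-\lambda(1-\lambda)\,d(p,p')^2 .
\end{equation}
Given four points $p_0,p_1,p_2,p_3$, let $c$ be the midpoint of $p_0$ and $p_2$. Applying \eqref{cn} with $z=p_1$ and $z=p_3$, and using $d(p_1,p_3)^2\le2d(p_1,c)^2+2d(p_3,c)^2$, we get the quadrilateral inequality
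\begin{equation}\label{quad}
d(p_0,p_2)^2+d(p_1,p_3)^2\le d(p_0,p_1)^2+d(p_1,p_2)^2+d(p_2,p_3)^2+d(p_3,p_0)^2 .
\end{equation}

\begin{lemma}\label{noquad}
If $G$ contains a Gersten pair, then no admissible pseudometric on $G_\omega$ satisfies \eqref{quad} for all quadruples of points.
\end{lemma}

\begin{proof}
Suppose that $D$ does, and keep the notation of Corollary~\ref{equal}. Given $p$ and $m$, put
$$p_0=p,\qquad p_1=p(ta)^m,\qquad p_2=pt^{2m},\qquad p_3=p(ta^{-1})^m .$$
Then $p_2=p_1(ta^{-1})^m=p_3(ta)^m$, so each of the four sides has length at most $\s\|m\|$. Since $p_1=p_3a^{2m}$, we have $D(p_1,p_3)\ge2\kappa\|m\|/L$. Dividing \eqref{quad} by $4\|m\|^2$ gives
$$\left(\frac{D(p,pt^{2m})}{2\|m\|}\right)^2+\frac{\kappa^2}{L^2}\le\s^2 .$$
Taking the supremum and using Lemma~\ref{stretch}(ii), we obtain $\s^2+\kappa^2/L^2\le\s^2$, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem A]
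By Claim~\ref{key}, $G$ contains a Gersten pair. By Lemma~\ref{noquad}, it has no quasi-isometric embedding in a space $X$ for which $X_\omega$ satisfies \eqref{quad}. This inequality is preserved by rescaling and by limits, so it holds in $X_\omega$ when $X$ is CAT(0). The asymptotic cones of a geodesic hyperbolic space are $\rr$-trees, and \eqref{quad} passes to $\ell^2$-products. Hence it also holds in $X_\omega$ when $X$ is a finite product of geodesic hyperbolic spaces with the $\ell^2$ metric. Finally, every mapping class group embeds quasi-isometrically in such a product \cite{bbf}.
\end{proof}

\section{Gersten triples obstruct embeddings in $L^1$}

We first describe a class of metrics that covers all the targets in Theorem B.

\begin{definition}
Let $1\le q<\infty$. A \emph{$q$-norm} on $\rr^k$ is a norm that is invariant under changing the signs of coordinates and satisfies
\begin{equation}\label{qnorm}
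\|\xi+\eta\|^q\ge\|\xi\|^q+\|\eta\|^q\qquad\text{whenever }\xi,\eta\ge0 .
\end{equation}
A \emph{$q$-product} is a product $X_1\times\dots\times X_k$ of CAT(0) spaces, in which the distance between two points is a given $q$-norm of the vector of distances in the factors. When this norm is the sum of the absolute values of the coordinates, we speak of an \emph{$\ell^1$-product}. A pseudometric is \emph{$q$-tame} if its restriction to each finite set is a limit of pseudometrics pulled back from $q$-products.
\end{definition}

The $q$-tame pseudometrics on a given finite set form a closed set, invariant under rescaling. It follows that if $X$ is $q$-tame, then so is $X_\omega$.

\begin{lemma}\label{examples}
The space $L^1$ and all $\ell^1$-sums of CAT(0) spaces are $1$-tame. Every Banach lattice of finite cotype has an equivalent norm that is $q$-tame for some $q<\infty$.
\end{lemma}

\begin{proof}
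For $L^1$ we approximate by simple functions, and for an $\ell^1$-sum we discard all but finitely many factors.

For a lattice $E$ of finite cotype we use the following facts from \cite[Sections 1.a, 1.d and 1.f]{lt}. The lattice is order complete, it is $q$-concave for some $q<\infty$, and it has an equivalent lattice norm whose $q$-concavity constant is $1$. For this norm and $\xi,\eta\ge0$,
$$\|\xi\|^q+\|\eta\|^q\le\|(\xi^q+\eta^q)^{1/q}\|^q\le\|\xi+\eta\|^q .$$
By Freudenthal's spectral theorem, any finite subset of an order complete Banach lattice can be approximated arbitrarily well inside the span of finitely many disjoint positive vectors. Such a span is a $q$-product of lines.
\end{proof}

Theorem B will follow from the next statement.

\begin{theorem}\label{main}
If a finitely generated group $G$ contains a Gersten triple, then no admissible pseudometric on $G_\omega$ is $q$-tame, for any $q<\infty$.
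\end{theorem}

The quadrilateral of Section 4 will be replaced by a larger finite configuration. For $N\ge1$, let $T_N$ be the binary tree of depth $N$. Its vertices are the words $v$ of length $|v|\le N$ in the letters $1$ and $2$, its root $o$ is the empty word, and $d_T$ is its path metric. Put
$$Z_N=T_N\times\{0,1,\dots,5N\},\qquad\alpha=(o,0),\qquad\beta=(o,5N).$$
A \emph{step} goes from $(v,j)$ to $(v',j+1)$, where $d_T(v,v')\le1$. A \emph{path} is a sequence of $5N$ consecutive steps from $\alpha$ to $\beta$. The union of all paths is the \emph{spindle}
$$\Sigma_N=\{(v,j)\in Z_N\mid |v|\le j\le5N-|v|\}.$$
Every step with both ends in $\Sigma_N$ belongs to a path. Note also that $(v,j)\in\Sigma_N$ for every $v$ when $N\le j\le4N$.

\begin{definition}
Let $\gamma>0$. A pseudometric $\delta$ on $Z_N$ is \emph{$\gamma$-thick} if
\begin{enumerate}
\item every step has length at most $1$,
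\item $\delta(\alpha,\beta)=5N$, and
\item $\delta\big((v,j),(v',j)\big)\ge\gamma\,d_T(v,v')$ for all $v,v'$ and all $j$ with $3N\le j\le4N$.
\end{enumerate}
\end{definition}

By (1) and (2), every path is a geodesic for $\delta$, and every step in $\Sigma_N$ has length exactly $1$.

\begin{lemma}\label{thick}
Suppose that $G$ contains a Gersten triple and that $G_\omega$ has an admissible $q$-tame pseudometric. Then there is $\gamma\in(0,1]$ such that, for every $N$, the set $Z_N$ has a $\gamma$-thick $q$-tame pseudometric.
\end{lemma}

\begin{proof}
Let $(t,a,a')$ be the triple and $D$ the pseudometric, with constant $L$. Choose $\kappa>0$ such that $|w|\ge\kappa|w|_K$ on $K=\langle a,a'\rangle$, where $|w|_K$ is the length in the basis $a,a'$. Put $\s=\s(t)$ and $\gamma=\kappa/(L\s)$. By Corollary~\ref{equal}, $0<\gamma\le1$.

Fix $N$, and let $\epsilon>0$. By Lemma~\ref{stretch}(ii) there are $p$ and $m$ with
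\begin{equation}\label{almost}
D(p,pt^{5Nm})\ge(1-\epsilon)\,5N\s\|m\| .
\end{equation}
For a vertex $v=v_1\cdots v_k$ of $T_N$ and $0\le j\le5N$, define elements of $G_\omega$ by
$$w(v)=(a')^{v_1}a^m\cdots(a')^{v_k}a^m,\qquad P(v,j)=p\,w(v)\,t^{jm}.$$
Let $v'$ be obtained from $v$ by appending the letter $e$. Since $t$ commutes with $K$,
\begin{align*}
P(v,j+1)&=P(v,j)\,t^m,\\
P(v',j+1)&=P(v,j)\,(a')^{e}\,(ta)^m,\\
P(v,j+1)&=P(v',j)\,(ta^{-1})^m\,(a')^{-e}.
\end{align*}
Right multiplication by $(a')^{\pm e}$ moves points by distance zero. By Corollary~\ref{equal}, the ends of any step are therefore sent to points at most $\s\|m\|$ apart.

For arbitrary vertices $v$ and $v'$ we have $P(v,j)^{-1}P(v',j)=w(v)^{-1}w(v')$. After the common prefix of $v$ and $v'$ is cancelled, the $i$th term of this sequence contains $d_T(v,v')$ syllables $a^{\pm m_i}$, separated by nonzero powers of $a'$. Its length in $K$ is at least $m_i\,d_T(v,v')$. Hence
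$$D\big(P(v,j),P(v',j)\big)\ge\frac{\kappa}{L}\,\|m\|\,d_T(v,v').$$

Let $\delta_\epsilon$ be the pullback of $D/(\s\|m\|)$ by $P$. It is $q$-tame and satisfies (1) and (3), and $\delta_\epsilon(\alpha,\beta)\ge(1-\epsilon)5N$ by \eqref{almost}. Condition (1) bounds $\delta_\epsilon$ independently of $\epsilon$, and gives $\delta_\epsilon(\alpha,\beta)\le 5N$. Any subsequential limit as $\epsilon\to0$ is the required pseudometric.
\end{proof}

The next three lemmas simplify such a pseudometric in stages.

\begin{lemma}\label{tolone}
Let $\delta$ be a $\gamma$-thick $q$-tame pseudometric on $Z_N$, where $0<\gamma\le1$, and put
$$\gamma'=2-(2^q-\gamma^q)^{1/q}>0 .$$
Then $Z_N$ has a $\gamma'$-thick pseudometric $\delta'$ that is a limit of pullbacks from $\ell^1$-products.
\end{lemma}

\begin{proof}
Choose a sequence of maps from $Z_N$ to $q$-products whose pullbacks converge to $\delta$. We suppress the index of this sequence, and all limits below are taken along it. Let $\Delta(z,z')$ be the vector of distances between the images of $z$ and $z'$ in the factors, so that $\|\Delta(z,z')\|\to\delta(z,z')$.

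Choose a linear functional $\psi$ of dual norm at most $1$ with $\psi(\Delta(\alpha,\beta))=\|\Delta(\alpha,\beta)\|$. The norm is invariant under sign changes and $\Delta(\alpha,\beta)\ge0$, so we may replace the coefficients of $\psi$ by their absolute values. Then $\psi\circ\Delta$ is a pullback from the $\ell^1$-product of rescaled copies of the factors. After passing to a subsequence, it converges to a pseudometric $\delta'$ with $\delta'\le\delta$ and $\delta'(\alpha,\beta)=5N$. Thus $\delta'$ satisfies (1) and (2), and every step in $\Sigma_N$ has $\delta'$-length $1$.

To prove (3), let $z=(v,j)$ and $z'=(v',j)$ with $3N\le j\le4N$, and put $k=d_T(v,v')\le2N$. The point $(v,j-k)$ is joined to $z$ by $k$ steps, and to $z'$ by $k$ steps. All of them lie in $\Sigma_N$, because $j-k\ge N$. Let $\eta$ be the sum of the vectors $\Delta$ over these $2k$ steps, and let $\xi=\Delta(z,z')$. The triangle inequality in each factor gives $0\le\xi\le\eta$, and we have
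$$\psi(\eta)\to2k,\qquad\limsup\|\eta\|\le2k,\qquad\lim\|\xi\|\ge\gamma k .$$
By \eqref{qnorm},
$$\psi(\eta-\xi)\le\|\eta-\xi\|\le\big(\|\eta\|^q-\|\xi\|^q\big)^{1/q}.$$
Hence $\delta'(z,z')=\lim\psi(\xi)\ge2k-(2^q-\gamma^q)^{1/q}k=\gamma'k$.
\end{proof}

For a subset $S$ of a finite set, the \emph{cut pseudometric} $\delta_S(z,z')$ is $1$ if exactly one of $z$ and $z'$ lies in $S$, and $0$ otherwise. The nonnegative combinations of cut pseudometrics form a closed cone. This cone contains every pullback from an $\ell^1$-product of intervals, as one sees by integrating over the superlevel sets of the coordinates.

\begin{lemma}\label{straighten}
The restriction of $\delta'$ to $\Sigma_N$ is a nonnegative combination of cut pseudometrics.
\end{lemma}

\begin{proof}
Consider one of the approximating maps $f=(f_i)$ to an $\ell^1$-product $\prod X_i$, and a point $z\in\Sigma_N$. Put
$$\ell_i=d(f_i\alpha,f_i\beta),\qquad A_i=d(f_i\alpha,f_iz),\qquad B_i=d(f_iz,f_i\beta),\qquad e_i=A_i+B_i-\ell_i\ge0 .$$
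Let $g_i(z)$ be the point dividing the geodesic from $f_i\alpha$ to $f_i\beta$ in the ratio $A_i:B_i$. (If $A_i+B_i=0$, take $g_i(z)=f_iz$.) By \eqref{cn},
$$d(f_iz,g_i(z))^2\le A_iB_i\left(1-\frac{\ell_i^2}{(A_i+B_i)^2}\right)\le\frac{e_i(e_i+2\ell_i)}{4}.$$
The Cauchy--Schwarz inequality now gives
$$\sum_i d(f_iz,g_i(z))\le\frac12\Big(\sum_i e_i\Big)^{1/2}\Big(\sum_i e_i+2\sum_i\ell_i\Big)^{1/2}.$$
Along the approximating sequence, $\sum\ell_i$ tends to $5N$. Also $\sum e_i$ tends to $\delta'(\alpha,z)+\delta'(z,\beta)-\delta'(\alpha,\beta)$, which is zero because $z$ lies on a path. So on $\Sigma_N$ the pullbacks by the maps $g=(g_i)$ also converge to $\delta'$. These maps take values in $\ell^1$-products of intervals.
\end{proof}

We now use the fact that a cut can meet a geodesic only once. Monotone cuts of this kind underlie the lower bounds for $L^1$ embeddings of Lee and Raghavendra \cite{lr} and of Cheeger and Kleiner \cite{ck2}. Here they turn out to be bounded by graphs of Lipschitz functions on the tree.

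\begin{lemma}\label{hilbert}
There is a map $h$ from $T_N$ to a Hilbert space such that
$$\frac{\gamma'}{5}\,d_T(v,v')\le\|h(v)-h(v')\|\le d_T(v,v')\qquad\text{for all }v,v'.$$
\end{lemma}

\begin{proof}
By Lemma~\ref{straighten} we may write $\delta'=\sum_S\lambda_S\delta_S$ on $\Sigma_N$, where each $\lambda_S$ is positive and each $S$ is a nonempty subset of $\Sigma_N$ not containing $\alpha$. Let $z_0,\dots,z_{5N}$ be a path. It is a geodesic for $\delta'$, so the triangle inequality along it is an equality for every $S$:
\begin{equation}\label{once}
\sum_j\delta_S(z_j,z_{j+1})=\delta_S(\alpha,\beta)\le1 .
\end{equation}
Taking a path through a point of $S$ shows that $\beta\in S$. Hence
$$\sum_S\lambda_S=\delta'(\alpha,\beta)=5N,$$
and the numbers $\mu_S=\lambda_S/5N$ form a probability measure $\mu$. Equation \eqref{once} also shows that no path leaves $S$ after entering it. Thus a step in $\Sigma_N$ that starts in $S$ ends in $S$.

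Let $I_S(v)$ be the set of integers $j\in[3N,4N]$ with $(v,j)\in S$, and let $h_S(v)$ be its cardinality. If $j\in I_S(v)$, $j<4N$ and $d_T(v,v')\le1$, then $j+1\in I_S(v')$. This has two consequences. Taking $v'$ adjacent to $v$ shows that $h_S$ is $1$-Lipschitz on $T_N$. Taking $v'=v$ shows that $I_S(v)$ is a terminal segment of $[3N,4N]$, so that for all $v$ and $v'$,
$$|h_S(v)-h_S(v')|=\sum_{j=3N}^{4N}\delta_S\big((v,j),(v',j)\big).$$
Multiply by $\mu_S$, sum over $S$, and use condition (3). We find
$$\frac{N+1}{5N}\,\gamma'\,d_T(v,v')\le\sum_S\mu_S|h_S(v)-h_S(v')|\le\Big(\sum_S\mu_S|h_S(v)-h_S(v')|^2\Big)^{1/2}\le d_T(v,v').$$
So $h(v)=(h_S(v))_S\in L^2(\mu)$ is the required map.
\end{proof}

The contradiction comes from the following theorem.

\begin{theorem}[Bourgain, \cite{bou}]\label{bourgain}
There is $c>0$ such that every embedding of $T_N$ in a Hilbert space has bi-Lipschitz distortion at least $c\sqrt{\log N}$.
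\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that some admissible pseudometric is $q$-tame. By Lemmas \ref{thick}, \ref{tolone} and \ref{hilbert}, each $T_N$ embeds in Hilbert space with distortion at most $5/\gamma'$, and $\gamma'$ does not depend on $N$. This contradicts Theorem~\ref{bourgain}.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $X$ be one of the spaces in the statement. By Lemma~\ref{examples}, after passing to an equivalent norm if necessary, $X$ is $q$-tame for some $q<\infty$. Then $X_\omega$ is $q$-tame too. A quasi-isometric embedding of $G$ in $X$ would pull back an admissible $q$-tame pseudometric to $G_\omega$. By Claim~\ref{key} and Theorem~\ref{main}, there is no such pseudometric.
\end{proof}

\begin{corollary}\label{final}
Let $G$ be as in Theorem A.
\begin{enumerate}
\item[\rm(i)] $G$ embeds quasi-isometrically in a Banach lattice $E$ if and only if $E$ does not have finite cotype.
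\item[\rm(ii)] $G$ has no quasi-isometric embedding in a median metric space. This includes the $1$-skeleton of any CAT(0) cube complex, of finite or infinite dimension.
\item[\rm(iii)] $G$ has no quasi-isometric embedding in a geodesic coarse median space of finite rank, or in a hierarchically hyperbolic space.
\end{enumerate}
\end{corollary}

\begin{proof}
One direction of (i) is Theorem B. The other holds because every locally finite metric space has a bi-Lipschitz embedding in every Banach space without finite cotype \cite{bl}. Median metric spaces embed isometrically in $L^1$ spaces \cite{cdh}, which gives (ii). The asymptotic cones of a geodesic coarse median space of finite rank are bi-Lipschitz equivalent to median metric spaces \cite{bo2}, and these are $1$-tame, so Theorem~\ref{main} applies. Hierarchically hyperbolic spaces are coarse median of finite rank \cite{bhs}, which completes the proof of (iii).
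\end{proof}

\end{document}
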